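\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\fm{\mathfrak m}
\def\ff{\mathfrak f}
\def\co{\operatorname{co}}
\def\dv{\operatorname{div}}
\def\tp{\tilde\phi}

\begin{document}
\title[Gaps in the spectrum of maximal curves]{On the gaps in the spectrum of maximal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, if $q$ is not a cube, the genus of every $\F_{q^2}$-maximal curve is $q^2/2d+O(q)$ for some positive integer $d$. Thus the gaps between the largest genera continue down to genus of order $q^{3/2}$. If $q$ is a cube, the only exceptions are coverings which resemble the Giulietti--Korchm\'aros curve. Both statements come from a structure theorem in which the exponent $3/2$ is best possible.
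\end{abstract}
\maketitle

\section{Introduction}

A curve of genus $g$ over $\F_{q^2}$ is \emph{maximal} if it has $q^2+1+2gq$ rational points. The main problem about these curves is to describe the \emph{spectrum}, that is, the set of their genera for a given $q$.

The upper part of the spectrum is very sparse. The largest genus is $q(q-1)/2$ \cite{ih}, attained only by the Hermitian curve \cite{rs}. The second is $\lfloor (q-1)^2/4\rfloor$ \cite{ft}. Cossidente, Korchm\'aros and Torres \cite{ckt} classified the Galois quotients of prime degree of the Hermitian curve and expected that few maximal curves have genus close to the upper bound. Their candidate $\lfloor (q^2-q+4)/6\rfloor$ for the third largest genus was confirmed in \cite{kt2}, and a further gap was found in \cite{ta}. The strongest result known to us is due to Ma and Wang \cite[Theorem A]{mw}. For $q\ge125$, every maximal curve of genus greater than
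$$g_*=(q^{5/3}-2q+q^{2/3})/2$$
is a Galois quotient of the Hermitian curve, and the only maximal curve of genus $g_*$ is the Giulietti--Korchm\'aros curve \cite{gk}, which exists when $q$ is a cube. In particular, above $g_*$ the genera lie within $O(q)$ of the numbers $q^2/2d$.

Consecutive numbers $q^2/2d$ are much more than $q$ apart as long as $d$ is small compared with $\sqrt q$. So this pattern could persist down to genus of order $q^{3/2}$, and no further. Our goal is to prove that it does. Theorem \ref{main} divides all maximal curves of genus at least a constant times $q^{3/2}$ into two types. Those of the first type have the genera just described. Those of the second type exist only when $q$ is a cube. We do not prove that the two types consist of quotients of the Hermitian and of the Giulietti--Korchm\'aros curve; see Remark \ref{open}.

As in \cite{mw}, we put the curve on a surface of small degree and study, by means of heights, the sections of this surface by the tangent hyperplanes of a Hermitian variety, together with their tangent map. Ma and Wang show that in their range this map is birational, apart from one curve. Most of our work concerns the case in which it is not. Sections \ref{s2}--\ref{s4} set up the surface and the tools. In Section \ref{s5} we find hyperplane sections with a point of very high multiplicity. In Section \ref{s6} we show that these cannot form a two-dimensional family, and in Section \ref{s7} that a one-dimensional family forces $q$ to be a cube. Section \ref{s8} contains the consequences for the spectrum.

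Throughout, $p$ is the characteristic, $k$ is the algebraic closure of $\F_{q^2}$, $\Phi$ is the Frobenius map over $\F_{q^2}$, and $Q=q+1$. The \emph{Frobenius dimension} of a maximal curve is $\dim|QP_0|$, where $P_0$ is a rational point.

\section{The theorem, and a surface through the curve}\label{s2}

\begin{theorem}\label{main}
There is an absolute constant $A_0$ such that every $\F_{q^2}$-maximal curve $X$ of genus $g\ge A_0q^{3/2}$ is of one of the following types.
\begin{enumerate}
\item[(I)] There is a positive integer $d$ with
$$-2q\le 2g-q^2/d\le 3q .$$
In its Hermitian embedding $X$ lies on a rational surface of degree $d$, and its Frobenius dimension is at least $(d+3)/2$.
\item[(II)] We have $q=a^3$, and there is a separable covering $X\to Y$ whose degree $M$ divides $a^2-a+1$. The curve $Y$ is maximal over $\F_{a^2}$, and the covering is totally ramified over at least $g/M$ points of $Y(\F_{a^2})$.
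\end{enumerate}
\end{theorem}

\begin{remark}
The Giulietti--Korchm\'aros curve is of type (II), with $Y$ the Hermitian curve over $\F_{a^2}$. The exponent $3/2$ cannot be lowered. For $u=2^{2i+1}$ and $q=u^2$, Skabelund's covering of the Suzuki curve \cite{sk} is $\F_{q^2}$-maximal of genus $(u^3-2u^2+u)/2\sim q^{3/2}/2$. It has Frobenius dimension $5$ by \cite{blm}. It is of neither type when $i$ is large and $3\nmid 2i+1$.
\end{remark}

Suppose the theorem is false. Then there is a sequence of maximal curves of neither type with $g/q^{3/2}\to\infty$. The symbols $o$, $O$ and $\sim$ refer to this sequence, and we pass to subsequences freely.

For a point $x$ of $\P^r$, let $x^q$ be obtained by raising the coordinates to the $q$-th power. For a variety or map $Z$, let $Z'$ be obtained by doing so to the coefficients. We identify points with hyperplanes by means of $B(x,y)=\sum x_iy_i$. By the embedding theorem of Korchm\'aros and Torres (\cite{kt1}; see also \cite[\S2.1]{mw}), a subseries of $|QP_0|$ embeds $X$ over $\F_{q^2}$ as a nondegenerate curve in $\P^r$, in such a way that the hyperplane $P^q$ cuts out $qP+\Phi(P)$ for every $P\in X$. This is the Hermitian embedding. Equivalently,
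\begin{equation}\label{fund}
\dv B|_{X\times X'}=\{y=x^q\}+\{x=y^q\}.
\end{equation}
These two curves meet transversally at the points $(P,P^q)$ with $P$ rational. It follows that, for every $P\in X$,
\begin{equation}\label{perp}
(\text{tangent line of $X$ at $P$})^\perp\cap X'=\{P^q\}\quad\text{as schemes}.
\end{equation}
Raising to the $q$-th power exchanges the roles of $x$ and $y$; we refer to this as \emph{symmetry}.

We use standard surface theory \cite{ba}, in particular the following two facts. By the Hodge index theorem, nef divisors satisfy
\begin{equation}\label{hodge}
(A_1\cdot A_2)\,A_3^2\le2(A_1\cdot A_3)(A_2\cdot A_3).
\end{equation}
If $A$ is the moving part of a linear system on a smooth surface, and the system defines a map of degree $h$ on a smooth curve $Z$, then resolving the base points gives
\begin{equation}\label{base}
h\le A\cdot Z\le h+A^2 .
\end{equation}

The next lemma is a crude form of Halphen's bound.

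\begin{lemma}\label{halphen}
An integral curve in $\P^3$ of degree $e$ and arithmetic genus $\gamma>0$ lies on a surface of degree at most $16e^2/\gamma$.
\end{lemma}

\begin{proof}
The curve imposes at most $ie+1$ conditions on forms of degree $i$. So the least degree $u$ of a surface through it satisfies $u^2\le6e$. Put $v=\lceil7e/u\rceil\ge u$. The forms of degree $v$ modulo that surface form a space of dimension at least $uv^2/6>ve+1$. Hence the curve lies in a complete intersection of type $(u,v)$. Its general plane section then imposes independent conditions in degrees $\ge u+v-2$, and Castelnuovo's argument gives $\gamma\le e(u+v)\le16e^2/u$.
\end{proof}

\begin{proposition}\label{surface}
The curve $X$ lies on an integral surface $S_0\subset\P^r$ of degree $s=o(\sqrt q)$, defined over $\F_{q^2}$.
\end{proposition}

\begin{proof}
Embed $X$ in $\P^3$ by four forms $z_i=\sum c_{ij}x_j$ with indeterminate coefficients. By Lemma \ref{halphen}, the least degree $e$ of a surface $F=0$ through the image is $o(\sqrt q)$. By B\'ezout's theorem this surface is unique, so we may take $F$ over $k(c_{ij})$. Some partial derivative $F_i$ is nonzero, and by minimality it does not vanish on $X$. Differentiating $F(z)=0$ with respect to $c_{ij}$, we get forms $G_j$ of degree $e$ with $x_jF_i(z)=G_j(z)$ on $X$.

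Now give the $c_{ij}$ general values in $k$. The $G_j$ define a rational map from $\{F=0\}$ to $\P^r$. It is a section of the projection, since $\sum_jc_{lj}G_j-z_lF_i$ vanishes on $X$ and so is a multiple of $F$. Its image $S_0$ is thus a surface containing $X$.

On the minimal resolution of $\{F=0\}$, the canonical class is $e-4$ times a plane section minus an effective divisor not containing $X$. Hence $X^2\ge2g-2-eQ\ge g$. The moving part $A$ of the system $(G_j)$ has $A\cdot X\le eQ=o(g)$, so $A^2\le(A\cdot X)^2/X^2=o(A\cdot X)$. By \eqref{base}, $A\cdot X\le2Q$, and therefore $s\le A^2\le4Q^2/g$. By B\'ezout's theorem $S_0$ is unique, hence defined over $\F_{q^2}$.
\end{proof}

Let $\bar S$ be the normalization of $S_0$, let $S$ be its minimal resolution, and let $L$ be the hyperplane class. Write $S_y\subset S$ and $S'_x\subset S'$ for the sections by the hyperplanes $y$ and $x$.

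Project $S_0$ generically to $\P^3$. The singular locus lies on a polar surface of degree less than $s$, which does not contain $X$. So $X$ lifts to $S$, and $S\to S_0$ is an isomorphism at all but at most $sQ$ points of $X$. We call the exceptions \emph{bad} points. As above, $K_S\cdot L\le s(s-4)$ and $K_S\cdot X\le sQ$. So $X^2\ge g$ and $X$ is nef. By Mori's cone theorem \cite{mo}, $K_S+3L$ is nef. Put
$$H=K_S+4L,\quad \pi=H\cdot L,\quad \delta=H\cdot X,\quad m=Q/s,\quad\eta=q/s^2 .$$
Then $s\le\pi\le s^2$ and $\eta\to\infty$.

The forms $z_0dz_i-z_idz_0$ give two sections $\theta_1,\theta_2$ of $T_S(K_S+2L)$ which are independent at a general point of $X$. Contraction with them embeds $\Omega^1_S$ in $\mathcal O(H)^2$, and likewise after restriction to $X$.

\section{The tangent map}\label{s3}

Let $K=k(X)$ and let $\xi\in X(K)$ be the generic point. The \emph{height} $h(y)$ of $y\in\P^r(\bar K)$ is the degree of $y^*\mathcal O(1)$; thus $h(\xi)=Q$ and $h(\xi^q)=qQ$. The height of a form is that of its vector of coefficients. For $y\ne y'$, let $\co(y,y')$ be the number of common zeros of the $2\times2$ minors of $(y,y')$, with multiplicities. It is at most $h(y)+h(y')$. Heights, numbers of zeros and intersection numbers computed over a finite extension of $K$ are always divided by the degree of the extension.

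\begin{lemma}\label{integral}
The curves $S'_\xi$ and $S_{\xi^q}$ are geometrically integral.
\end{lemma}

\begin{proof}
The second is a twist of the first. By \eqref{fund}, $S'_\xi$ cuts $q\,\xi^{1/q}+\xi^q$ on $X'$. No component of $S'_\xi$ is defined over $k$, because $X$ spans $\P^r$. So every component $E$ is nef, and $E\cdot X'\ge X^2/2Q>s+1$ by \eqref{hodge}. Two distinct components would then meet at $\xi^{1/q}$ with multiplicity greater than $s=L^2$, which is impossible. The only component is reduced, since it meets $X'$ transversally at $\xi^q$.
\end{proof}

In particular $S'_\xi$ lies in no hyperplane other than $\xi$. Let $C$ be its normalization over $\bar K$, and let $\cC$ be the normalization of $\{B=0\}\subset X\times\bar S'$. The surface $\cC$ is fibred over $X$, with fibre class $\ff$, and it is finite of degree $Q$ over $\bar S'$. We have $L'^2=sQ$ and $L'\cdot\ff=s$. Points of $C$ are regarded as sections of $\cC$ after a base change. The pull-back of $X'$ is $X_1+X_2$, where $X_1$ is the section $\xi^q$ and $X_2=\{x=y^q\}$.

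On normal surfaces we use Mumford's intersection numbers \cite{mu1}. The local intersection number of two distinct curves is nonnegative. It is at most the order, along one curve, of any function vanishing on the other.

Let $B_1$ be the derivative of $B$ along $X$. It is a section of class $L'+(2g-2+Q)\ff$ on $\cC$, and it vanishes on $X_1$. Write
$$\dv B_1=X_1+\Omega_0+V,\qquad\Omega_0=\sum\nu_\phi\phi,\qquad \sum\nu_\phi=s-1,$$
with $V$ vertical and $\phi\in C$. Intersecting with $L'$ gives
\begin{equation}\label{Xi}
\sum\nu_\phi h(\phi)+L'\cdot V=s(2g-2+2Q)-qQ\le s\delta ,
\end{equation}
where the inequality follows from $sX^2\le Q^2$. The left side is nonnegative, so
\begin{equation}\label{genus}
qQ/s-2Q\le2g-2\le Q^2/s+K_S\cdot X .
\end{equation}
Hence $2g\sim X^2\sim mQ$. Also $\xi^q$ does not occur in $\Omega_0$, since $s\delta=o(q^2)$. The class $X-mL$ is orthogonal to $L$ and has square $o(X^2)$. So the Hodge index theorem gives
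\begin{equation}\label{prop}
A\cdot X\sim m\,A\cdot L\quad\text{for every nef $A$;\quad in particular } \delta\sim m\pi .
\end{equation}

The derivatives $\theta_1B,\theta_2B$ in the variable $x$ span a pencil on $\cC$, of class at most $L'+\delta\ff$. On $C$ it defines the \emph{tangent map}, which sends $y$ to the tangent direction of $S_y$ at $\xi$. Let $\kappa$ be its degree and $D$ its base divisor. The points of $D$ are those $y$ for which $S_y$ is singular at $\xi$.

A member of the pencil has total height at most $s(Q+\delta)<qQ$, so it cannot vanish at $\xi^q$. Therefore
\begin{equation}\label{w}
d_xB(\xi,\xi^q)\ne0\ \text{ has } O(q^2)\text{ zeros on }X,\qquad D\cdot X_1=O(q^2).
\end{equation}
Since $B_1$ belongs to the pencil over $K$, we have $\Omega_0=D+\Omega$ with $\Omega$ effective of degree $\kappa-1$.

\begin{proposition}\label{kappa1}
If $\kappa=1$, then $X$ is of type {\rm(I)} with $d=s$.
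\end{proposition}

\begin{proof}
The function field of $S'_\xi$ is rational over $K$. A derivative of the equation of a hypersurface lies in the conductor, so the conductor of $S'_\xi$ is at most $\Omega_0$. Hence the arithmetic genus of $S'_\xi$ is at most $(s-1)/2$, that is, $K_S\cdot L\le-3$. So $S$ is ruled. It is rational because it contains a rational curve of positive self-intersection. Riemann--Roch gives $h^0(S,L)\ge(s+5)/2$, and this space injects into $H^0(X,L)$. Finally $\pi<4s$, so $K_S\cdot X\le o(q)$ by \eqref{prop}. The bounds on $g$ follow from \eqref{genus}.
\end{proof}

From now on $\kappa\ge2$. We write $u\lesssim v$ for $u\le(\log\eta)^{O(1)}v$, and $u\ll v$ if $u\lesssim\eta^{-\epsilon}v$ for an absolute $\epsilon>0$. Thus $s\ll m$, $\pi\ll q$, and $\delta\lesssim sq\ll g$.

The next argument is modelled on Mumford's height inequality \cite{mu2}.

\begin{lemma}\label{NT}
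We have $\pi^2\gtrsim\kappa q$. In particular $\pi\gg s$ and $\delta\gg q$.
\end{lemma}

\begin{proof}
We may assume $\pi\le\kappa m/100$. Work on the minimal resolution of $\{B=0\}\subset X\times S'$. By adjunction, $-X_1^2\le q\delta$ there. The moving part $A$ of the pencil satisfies $A\cdot\ff=\kappa$, $A\cdot L'\le2s\delta$ and $0\le A^2\le3s\delta$.

The value of the tangent map at $\xi^q$ is the direction of $X$. It is given by the normal components of $\theta_1$ and $\theta_2$, so its height is at most $X^2+\delta$. By \eqref{base}, $A\cdot X_1\le(1+o(1)+0.04\kappa)mq$.

The classes $D_1=sX_1-L'$ and $D_2=\kappa L'-sA$ are orthogonal to $\ff$, and
$$D_1\cdot D_2\ge0.4\,s\kappa q^2,\qquad-D_1^2\le3s^2q\delta,\qquad-D_2^2\le4\kappa s^2\delta .$$
The lemma follows from $(D_1\cdot D_2)^2\le D_1^2D_2^2$ and $s\delta\sim q\pi$.
\end{proof}

\begin{lemma}\label{Omega}
We have $\Omega\cdot X_1\sim q\delta$.
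\end{lemma}

\begin{proof}
Let $\bar X^2$ be the self-intersection of $X$ on $\bar S$. We first show that $\bar X^2-X^2=o(\delta)$.

Let $P\in X$ be singular on $\bar S$, with exceptional curves $E_0,\dots,E_{l-1}$. Let $Z=\sum z_iE_i$ be the exceptional part of the divisor of a function which vanishes at $P$ and has order one on $X$. Then $Z\cdot E_i\le0$. Also $X$ meets just one curve, say $E_0$, transversally, and $z_0=1$. Let $E^*=\sum u_iz_iE_i$ be such that $X+E^*$ is orthogonal to all $E_i$. The contribution of $P$ is
$$u_0=-(E^*)^2=\sum_{i<j}z_iz_j(E_i\cdot E_j)(u_i-u_j)^2-\sum_iz_i(Z\cdot E_i)u_i^2\ge u_0^2/l .$$
For the inequality, apply Cauchy--Schwarz along a chain from $E_0$ to a curve with $Z\cdot E_i<0$. So $u_0\le l$, and $\bar X^2-X^2\le b_2(S)$.

Now $H^2\ge0$ gives $K_S^2\ge-8\pi$. Restricting $K_S,K_S-L,\dots$ to a hyperplane section gives $p_g=O(\pi^2/s)$, and the same curve gives $b_1=O(\pi)$. By Noether's formula $b_2=O(\pi^2/s)=o(\delta)$.

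The number of rational points of $X$ is $Q^2+q(2g-2)=\dv B_1\cdot X_2\ge X_1\cdot X_2$. A rational point $P$ contributes $1$ to $X_1\cdot X_2$ unless it is bad or $d_yB(P,P^q)=0$. By symmetry and \eqref{w} there are $O(q^2)$ such exceptions. Hence
$$-X_1^2=X_1\cdot X_2-q\bar X^2=q(2g-2-\bar X^2)+O(q^2)\sim q\delta .$$
So $(\Omega_0+V)\cdot X_1\sim q\delta$. By \eqref{perp}, the image in $\bar S'$ of a component of $V$ has intersection number at most $1$ with $X'$. Thus $V\cdot X_1\le L'\cdot V\le s\delta$. Together with \eqref{w} this proves the lemma.
\end{proof}

\section{Extension from the curve to the surface}\label{s4}

Let $\rho:G\to S$ be generically finite of degree $j$, with $G$ smooth. Suppose that a single curve $X_G$ lies over $X$, and that it is separable of degree $j$ over $X$. The case $G=S$ is allowed. Define the \emph{height} of a divisor $A$ on $G$ as $A\cdot\rho^*X/j$. The height of a section, of a rational function or of a rational map is that of its divisor, polar divisor or moving part. Since $\rho^*X$ is nef,
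\begin{equation}\label{gen}
\begin{gathered}
\text{a nonzero section or function of height less than $iX^2$}\\
\text{does not vanish to order $i$ along $X_G$.}
\end{gathered}
\end{equation}

For $j=1$ the next lemma is in the spirit of Serrano's extension theorem \cite{se}.

\begin{lemma}\label{ext}
Let $y$ be a point of a projective space, separable of degree $j$ over $K$, with $j^2h(y)=o(g)$. Then there is a $G$ as above, with $k(X_G)=K(y)$, to which $y$ extends as a rational map of height $\sim h(y)$.
\end{lemma}

\begin{proof}
Put $h=h(y)$. First let $y$ be a single function $u\in K$, and put $e=\lfloor m/2\rfloor$. Projection to $\P^3$ shows that $h^0(S,eL)\ge(1-o(1))se^2/2$. By \eqref{gen} this space injects into $H^0(X,eL)$.

A form of degree $i<m$ through a general hyperplane section of $X$ contains the corresponding section of $S_0$. Hence $h^0(X,iL)-h^0(X,(i-1)L)\ge is-s^2$. Clifford's theorem and Riemann--Roch give $h^0(X,\lfloor m\rfloor L)\le(1+o(1))sm^2/2$. It follows that $h^0(X,eL)\le(1+o(1))se^2/2$.

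So $H^0(S,eL)$ and $uH^0(S,eL)$ meet nontrivially inside $H^0(X,eL+(u)_\infty)$, and $u$ extends to $S$. The moving part $A$ of the extension has $A\cdot X\le(\frac12+o(1))X^2$, and $A\cdot X\le h+(A\cdot X)^2/X^2$ by \eqref{base}. Hence $A\cdot X\sim h$.

By \eqref{gen}, extensions of height $o(g)$ are unique, and therefore additive. Applying the result to general combinations of the affine coordinates proves the case $j=1$.

In general, extend in this way the coefficients of the norm form $N(z)=\prod_\sigma B(z,y^\sigma)$, which has height $jh$. Take general $z_0,z_1$, and define $G$ by adjoining a root $\alpha$ of $N(z_1-\alpha z_0)$. The map $\tilde y=\operatorname{grad}N(z_1-\alpha z_0)$ extends $y$ and has height $O(jh)$. For a general $z$ put $u=B(z,\tilde y)/B(z_0,\tilde y)$. The function $N(z-uz_0)$ vanishes on $X_G$ and has height $O(j^2h)$, so it is zero. Thus $u$ is a generator of $k(G)$ whose minimal polynomial has height at most $(1+o(1))jh$. Hence $u$, and with it $\tilde y$, has height $\sim h$.
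\end{proof}

\begin{lemma}\label{uniq}
Put $\tau=64s^2/\pi$. Let $x$ be a point of $S$, over any algebraically closed field, at which $S\to S_0$ is an isomorphism. If $S_y$ and $S_{y'}$ both have multiplicity greater than $\tau$ at $x$, then they have a common component through $x$.
\end{lemma}

\begin{proof}
A general hyperplane section is integral, of arithmetic genus at least $\pi/4$. By Lemma \ref{halphen}, four general linear forms $z_0,\dots,z_3$ satisfy on it a nonzero relation $F$ of degree at most $\tau$. Having such a relation is a closed condition. So there is one for any four forms on any $S_y$.

Take $z_0=y'$, and take $z_1/z_3$, $z_2/z_3$ to be local coordinates at $x$. Write $F=z_0^iF_1$ with $z_0\nmid F_1$. Then $F_1(z)$ has multiplicity at most $\tau$ at $x$. If there were no common component, the local equation of $S_y$ would divide $F_1(z)$, which is impossible.
\end{proof}

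\section{Hyperplane sections of high multiplicity}\label{s5}

For $\phi\in\Omega$ put $c=\phi\cdot X_1\le\co(\phi,\xi^q)$ and $h=h(\phi)$. Call $\phi$ \emph{large} if
$$c\log\eta\ge q\delta/\kappa\qquad\text{and}\qquad c\log\eta\ge mh .$$
By \eqref{Xi}, the other points contribute $o(q\delta)$ to $\Omega\cdot X_1$. So the large points contribute $\sim q\delta$.

Fix a large point $\phi$. Put $\lambda=c/2g$ and $\varpi=-\phi^2$. Let $n$ be the intersection multiplicity of $S_\phi$ and $X$ at $\xi$.

\begin{lemma}\label{liou}
Let $F$ be a form of degree $e$ over $\bar K$, of finite order $i$ on $C$ at $\phi$. If $F(\xi^q)\ne0$, then $ic\le eqQ+h(F)$. If $F(\xi^q)=0$, then $i\varpi\ge c-eh-h(F)$.
\end{lemma}

\begin{proof}
The divisor of $F$ has class $eL'+h(F)\ff$. Intersect it with $X_1$ in the first case and with $\phi$ in the second.
\end{proof}

\begin{lemma}\label{mult}
We have
\begin{equation}\label{sizes}
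\begin{gathered}
\lambda\le(1+o(1))n,\qquad n\le s,\qquad h\lesssim\lambda q\ll g,\\
\lambda\gtrsim\pi/\kappa\gtrsim q/\pi,\qquad\lambda^2\gtrsim m\gg s .
\end{gathered}
\end{equation}
The multiplicity of $S_\phi$ at $\xi$ is $\gtrsim q/\pi\gg\tau$.
\end{lemma}

\begin{proof}
The second line follows from Lemma \ref{NT} and $\kappa\le s$. The curve $S_{\xi^q}$ is integral, is different from $S_\phi$, and has contact $q$ with $X$. Hence $n\le L^2=s$.

As in \cite{sv}, the $n$-th Hasse derivative of $B(x,\phi)$ along $X$ is a nonzero section of degree $n(2g-2)+Q+h$. The same derivative of $B(x,\xi^q)$ is zero. So the section vanishes on the coincidence divisor of $\phi$ and $\xi^q$, and $c\le n(2g-2)+Q+h$. Since $h\lesssim c/m$, the first line follows.

Let $\mu$ be the multiplicity. If $\mu=n$ we are done. Otherwise the tangent cone of $S_\phi$ contains the direction of $X$. The tangent cone is a section of $\operatorname{Sym}^\mu\Omega^1_S\otimes L\otimes\phi^*\mathcal O(1)$. Dividing it by the conormal form of $X$, we get $X^2\le(\mu-1)\delta+Q+h$. So $\mu\gtrsim q/\pi$.
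\end{proof}

Write $\phi=\phi_0^a$, where $a\in p^{\mathbb Z}$ is maximal such that $\phi_0\in\P^r$ is separable over $K$. Since $B(\xi,\phi)=0$, we have $a\le n$. Let $j=[K(\phi_0):K]$. The conjugates of $\phi$ all lie in $D$, so \eqref{w} gives
\begin{equation}\label{j}
j\lesssim s/\lambda,\qquad jh\lesssim sq .
\end{equation}
Let $\Sigma$ be the set of $P\in X$ such that $\phi$ specializes to $P^q$ at some place over $P$.

\begin{lemma}\label{hurw}
We have $(1-o(1))\,2g\lambda\le a(|\Sigma|+2g)$.
\end{lemma}

\begin{proof}
The point $\xi^{q/a}$ has zero differential. So at a place of $K(\phi_0)$, the order of coincidence of $\phi_0$ and $\xi^{q/a}$ is at most one more than the order of $d\phi_0$. The discriminant of $K(\phi_0)/K$ has degree at most $2j(j-1)h(\phi_0)$. Hence the normalized number of zeros of $d\phi_0$ is at most $2g-2+2jh(\phi_0)$. Multiplying by $a$ gives $c\le a(|\Sigma|+2g)+2jh$, and $jh\ll c$.
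\end{proof}

\begin{proposition}\label{dich}
We have $a\ge1$, and Lemma \ref{ext} extends $\phi_0$ to a map $\tp_0$ on some $G$. Put $\tp=\tp_0^{\,a}$. Then $B(x,\tp(x))=0$ identically. For general $x$, the multiplicity of $S_{\tp(x)}$ at $x$ is at least $a$, and it is $\gtrsim q/\pi$. If $|\Sigma|\le2g$, then $a\ge\lambda/3$ and $\tp(G)\subset S_0'$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $\tp(G)$ is a surface, and for general $x$ the hyperplane $\tp(x)$ is the only one whose section has multiplicity greater than $\tau$ at $x$.
\item[(ii)] $\tp(G)$ is a curve and $|\Sigma|\le2g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $|\Sigma|>2g$. Write $S_\phi=E+R$, where $E$ is a component through $\xi$. It is not defined over $k$, so it is nef. We claim that $R$ does not meet $X$.

If $R$ has a component not defined over $k$, then $E\cdot X$ and $R\cdot X$ both exceed $m/2+1$ by \eqref{prop}. For $P\in\Sigma$, the specializations of $E$ and $R$ then both meet $X$ at $P$ with multiplicity at least $m/2$. So $d_xB(\xi,\xi^q)$ vanishes to order at least $m/2$ at $P$. By \eqref{w} this gives $|\Sigma|=O(sq)$, a contradiction. If $R$ is defined over $k$, a point of $R\cap X$ would equal $P$ or $\Phi(P)$ for every $P\in\Sigma$, which is impossible.

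This proves the claim. Hence $E$ has multiplicity one in $S_\phi$, and $\phi$ is the only hyperplane containing $E$. By Lemma \ref{uniq}, $\phi$ is the only hyperplane with multiplicity greater than $\tau$ at $\xi$. So $\phi$ is $K$-rational, $j=1$, and Lemma \ref{ext} applies.

If $|\Sigma|\le2g$, then $a\ge\lambda/3$ by Lemma \ref{hurw}. So $h(\phi_0)\lesssim q$ and $j^2h(\phi_0)\ll sq$, and Lemma \ref{ext} applies again. The surface $S_0'$ is cut out by forms of degree $s$. Their twists, evaluated at $\tp_0$, have height $\lesssim sq$. So $\tp(G)\subset S_0'$ by \eqref{gen}.

In both cases \eqref{gen} gives $B(x,\tp(x))=0$. As $\tp$ is an $a$-th power, the generic multiplicity $\mu$ is at least $a$. If $\mu$ is less than the multiplicity at $\xi$, the generic tangent cone vanishes on $X_G$, so $X^2\le\mu\delta+Q+2h$. In either case $\mu\gtrsim q/\pi$.

If $\tp(G)$ is a curve, then $S_{\tp(x)}$ has a multiple component through $x$. So does $S_\phi$ at $\xi$, and therefore $|\Sigma|\le2g$. Suppose $\tp(G)$ is a surface. When $|\Sigma|>2g$, uniqueness at general $x$ follows from uniqueness at $\xi$. When $|\Sigma|\le2g$, the section $S_{\tp(x)}$ is a general $S_y$ with $y\in S_0'$. It is integral by Lemma \ref{integral}, and Lemma \ref{uniq} applies.
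\end{proof}

\section{There is no two-dimensional family}\label{s6}

\begin{proposition}\label{exotic}
Case {\rm(i)} of Proposition \ref{dich} does not occur.
\end{proposition}

Suppose it does. By the uniqueness statement, $j=1$, we may take $G=S$, and $\phi$ is the only large point of $\P^r$. We reach a contradiction in nine steps.

\subsection*{Step 1. The exponents}
Let $\theta$ be a derivation of $k(S)$ with $\tp_0\wedge\theta\tp_0\ne0$. The hyperplane $(\theta\tp_0)^a$ is an $a$-th Hasse derivative of $\tp$, so its multiplicity at $x$ is smaller than that of $\tp(x)$ by at most $a$. By uniqueness its multiplicity is at most $\tau$. Hence
\begin{equation}\label{a}
a\gtrsim q/\pi\gg\tau,\qquad B(x,(\theta\tp_0)^a)\ne0 .
\end{equation}
The second assertion holds because otherwise that multiplicity would be at least $a$. Note that $h(\phi_0)\lesssim\lambda\pi\ll\delta$.

Let $t_1$ and $w$ be general affine coordinates of $\tp_0$, and let $t_2$ be a general affine coordinate of $x$. Then $t_1,t_2$ form a separating basis of $k(S)$, and $t_1$ is separating on $X$. For a power $l$ of $p$, put $\cK_l=k(S)^l(t_1)$. Writing elements as $\sum_{i<l}u_i^lt_1^i$, we see that their orders along $X$ are multiples of $l$. So by \eqref{gen},
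\begin{equation}\label{gen2}
\text{a nonzero element of $\cK_l$ of height less than $lX^2$ does not vanish on $X$.}
\end{equation}

Let $\ell$ be the largest power of $p$ such that the affine coordinates of $\tp_0$ lie in $\cK_\ell$, and put $b=a\ell$. The separable closure of $k(\tp)$ in $k(S)$ is $\cK_\ell^{\,a}$. It has index $ab$ and contains $k(S)^b$.

Let $\partial_1^{(i)},\partial_2^{(i)}$ be the Hasse derivatives for $t_1,t_2$. By the formal inverse function theorem, the $i$-th derivatives of $w$ have poles bounded by $i$ times a fixed divisor of height $O(\delta)$. This divisor is supported on the zeros of $dt_1\wedge dt_2$ and the poles of $t_1,t_2,w$. Also, $dt_1$ and $dt_2$ have only $O(\delta)$ common zeros on $X$. So the slope $dt_2/dt_1$ of $X$ has height $\sim2g$.

\subsection*{Step 2. The curve $S'_\xi$ is smooth at $\phi$}
Suppose first that $\phi$ is singular on $S_0'$. Then $\Sigma$ consists of bad points, so $|\Sigma|\le2g$, $h(\phi_0)\lesssim q$ and $\tp(S)=S_0'$. A polar form of $S_0'$, evaluated at $\tp_0$, then contradicts \eqref{gen}. So $S_0'$ is smooth at $\phi$.

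Suppose next that the tangent plane at $\phi$ is orthogonal to $\xi$. It is defined over $K^p$, so it is orthogonal to the tangent line of $X$ at $\xi$. As in Proposition \ref{surface}, the Gauss map of $S_0'$ is given near $\phi$ by forms of degree $O(s)$. At $\phi$ these forms have $O(sh)\ll c$ common zeros. So at some place the order of coincidence of $\phi$ and $\xi^q$ exceeds their order. There the tangent planes at $\phi$ and at $\xi^q$ have the same limit. This limit contains the tangent line of $X'$, contrary to \eqref{perp}.

Thus a single point of $C$ is large. Put $\nu=\nu_\phi$. By Lemma \ref{Omega} and \eqref{w}, $\nu c\sim q\delta$. Next,
$$2g-2+Q+h=\phi\cdot\dv B_1=c-\nu\varpi+\phi\cdot(\Omega_0-\nu\phi+V).$$
By \eqref{Xi} the last term is at most $sh+s\delta$, which is $\ll c$ since $\pi\lesssim s\lambda$. Hence
\begin{equation}\label{nu}
\nu\lambda\sim\pi,\qquad\nu\varpi\sim c .
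\end{equation}
In particular $\nu\gg1$.

We shall use the following remark. On $\cC$, the functions of order at least $i$ along $\phi$, modulo those of higher order, form a line bundle on $X$ of degree at most $i\varpi$. Indeed, if a rational function has divisor $i\phi+R$, then $R\cdot\phi=i\varpi$. The local contributions to $R\cdot\phi$ are at least the orders of the corresponding section of that line bundle.

\subsection*{Step 3. We have $\nu\le(1+o(1))\lambda$}
By \eqref{nu} it suffices to exclude $\varpi\le(1-\epsilon)X^2$ for a fixed $\epsilon>0$. Let $T$ be the tangent line of $S'_\xi$ at $\phi$. By the remark, its height is at most $\varpi+2h$.

For $i\le\lambda/10$, the $i$-th Hasse derivative of $\xi$ with respect to a general affine coordinate is a linear form of height at most $c/4$, and it vanishes at $\xi^q$. By Lemma \ref{liou} its order on $C$ at $\phi$ is at least $\nu/2\ge2$. So it vanishes on $T$.

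The line $T$ is cut by $\xi$ on the tangent plane at $\phi$, which is defined over $K^a$. Therefore the slope of $T$ in that plane is killed by the Hasse derivatives of order at most $\min(a-1,\lambda/10)$. So $T=T_0^l$ for a power $l\gg\tau$ of $p$.

Extend $T_0$ to $S$ by Lemma \ref{ext}. The Pl\"ucker relations persist by \eqref{gen}. So does the relation $B(x,T)=0$, whose height is at most $(1-\epsilon+o(1))X^2$. We obtain a pencil of hyperplanes with multiplicity at least $l$ at a general $x$, contrary to uniqueness.

\subsection*{Step 4. We have $b\ge n$ and $\tp(S)=S_0'$}
Let $\Gamma$ be the branch at $\phi$ of the curve $\phi(X)$. It is smooth, and it meets $C$ with multiplicity $n/a$. Suppose $\ell<n/a$. Then, in the plane with coordinates $y_1=t_1^a$ and $y_2=w^a$, the branches $C$ and $\Gamma$ have the same Taylor coefficients $\gamma_1,\dots,\gamma_\ell$. On $X$ we have
$$\gamma_i=(\partial_1^{(i)}w)^a\quad(i<\ell),\qquad\gamma_\ell=\bigl(\partial_1^{(\ell)}w+(dt_2/dt_1)^\ell\,\partial_2^{(\ell)}w\bigr)^a .$$
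The function $\partial_2^{(\ell)}w\in\cK_\ell$ is nonzero and has height $O(\ell\delta)$. By \eqref{gen2} it does not vanish on $X$. So $h(\gamma_\ell)\sim2gb$.

On the other hand, put $e=\lceil20s/\lambda\rceil$. Consider the polynomials of degree at most $e$ in $y_1,y_2$ whose order on $C$ at $\phi$ is at least $e^2/4$. By the remark in Step 2 they form a vector bundle on $X$ of slope at least $-O(eh+e^2\varpi)$. Riemann--Roch (Siegel's lemma) yields a nonzero one, $F$, with
$$h(F)=O(eh+e^2\varpi+g)\lesssim gs^2/\pi\ll\min(c,ag).$$
The first inequality of Lemma \ref{liou} fails for $F$. So its order on $C$ is at least $(1-o(1))\nu$. This exceeds $e\ell$, because $e\ell\le es/a\lesssim\nu/\eta$.

Expand $F(y_1+u,\,y_2+\sum_{i<\ell}\gamma_iu^i+v)$ at $\phi$, giving $u$ and $v$ the weights $1$ and $\ell$. Its lowest weighted part $F_0$ has weight at most $e\ell$. Hence $F_0(1,\gamma_\ell)=0$. The height of a root is at most that of the polynomial, so
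$$h(\gamma_\ell)\le h(F)+eh+O(eb\delta)\ll gb ;$$
here we used $e\delta\lesssim q\nu\ll g$. This contradiction proves $b\ge n$.

The equations of $S_0'$, evaluated at $\tp_0$, are elements of $\cK_\ell$ of height $\lesssim s\lambda q/a\lesssim\ell sq$. By \eqref{gen2} they vanish identically. So $\tp(S)=S_0'$. We record that
\begin{equation}\label{ab}
\nu\le(1+o(1))\lambda\le(1+o(1))b,\qquad ab\gtrsim m .
\end{equation}

\subsection*{Step 5. The degree $\beta$ of $\tp:S\dashrightarrow S'$ satisfies $2\beta\le\pi$}
Pair $x$ and its two partial derivatives with $y$ and its two partial derivatives. The determinant is a section $W$ of $(K_S+3L)\boxtimes(K_{S'}+3L')$. On $\{B=0\}$ it equals
$$\pm(B_{x_1}\partial B_{x_2}-B_{x_2}\partial B_{x_1}),\qquad\partial=B_{y_1}\partial_{y_2}-B_{y_2}\partial_{y_1}.$$
It is nonzero at $(\xi,\xi^q)$, by \eqref{w} and because $B_1$ has a simple zero there.

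By Step 2, the threefold $\{B=0\}$ is smooth at a general point of the graph of $\tp$. Both $B_{x_i}$ vanish on that graph, so by the formula $W$ vanishes on it to order at least $2$. Restriction to a generic curve $S_y$ gives $2\beta\le(K_S+3L)\cdot L\le\pi$.

Thus $2ab\le\pi\sim\nu\lambda$. With \eqref{ab} and Lemma \ref{hurw} this gives
\begin{equation}\label{many}
a\le(\tfrac12+o(1))\lambda,\qquad\ell>1,\qquad|\Sigma|\ge(1-a/\lambda-o(1))\,2g\lambda/a .
\end{equation}

\subsection*{Step 6. We have $b\lesssim s$}
By \eqref{prop}, applied on $S$ and on $S'$, we have $\tp^*X'\cdot L\sim h$. Call $P\in\Sigma$ \emph{good} if it is not bad, $\tp$ is regular at $P$, and no curve through $P$ is contracted by $\tp$. The last two conditions exclude $O(h)$ points. So all but $o(g)$ points of $\Sigma$ are good.

Consider the points $z\in S(\bar K)$ over $\xi^q$ in the graph of $\tp$. Each has multiplicity at least $ab$ in the fibre. So there are at most $\pi/ab$ of them, and
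\begin{equation}\label{z}
\sum_zh(z)\le(1+o(1))\,qh/ab\lesssim\lambda q^2/ab .
\end{equation}
They are different from $\xi$. They are separable over $K$, since their degree over $K^q$ is at most $\beta<q$. At each good $P$ one of them specializes to $P$. Hence
$$g\lambda/a\lesssim\sum_z\co(z,\xi)\lesssim(\lambda q^2+q\pi)/ab\lesssim\lambda q^2/ab .$$
This proves $b\lesssim s$. In particular $b^2\ll q$.

\subsection*{Step 7. An identity on $S$}
Put $\psi=\tp'\circ\tp:S\dashrightarrow S$. By \eqref{hodge} its height is $\lesssim\lambda^2q$. By symmetry, the hyperplane $\psi(\xi)$ has multiplicity at least $a$ on $S'$ at $\phi$. Since $ac\gtrsim m^2q\gg q^2$, Lemma \ref{liou} shows that $B(\psi(\xi),\xi^q)=0$. It also shows that
\begin{equation}\label{ordpsi}
\text{the form $\psi(\xi)$ has order at least $(1-o(1))\nu$ on $C$ at $\phi$.}
\end{equation}

The function $B(\psi(x),x^q)$ lies in $\cK_\ell^{\,a^2}$ and vanishes on $X$. Unless it is zero, it therefore vanishes to order at least $ab\gtrsim m$. Its height is $O(q^2)\ll mX^2$. Hence
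\begin{equation}\label{ident}
B(\psi(x),x^q)=0\quad\text{on }S .
\end{equation}

At a general $x$, the equation of $S_{x^q}$ thus pulls back under $\psi$ into the Frobenius power $\fm_x^{[q]}$ of the maximal ideal. The map $\psi$ is flat at $x$, and $\fm_x^{[b^2]}\subset\psi^*\fm_{\psi(x)}$. Therefore
\begin{equation}\label{multpsi}
\text{$S_{x^q}$ has multiplicity at least $q/b^2>1$ at $\psi(x)$.}
\end{equation}
For a good $P$ we have $\psi(P)=\tp'(P^q)=\Phi(P)$. So $S_{P^q}$ is singular at $\Phi(P)$. By \eqref{fund} this forces $\Phi(P)=P$. Thus $\psi(P)=P$ for all good $P$.

\subsection*{Step 8. The exponent of $\psi$}
Let $N\ge a^2$ be the largest power of $p$ such that $\psi(\xi)$ is an $N$-th power. Let $\theta$ be a general combination of $\theta_1',\theta_2'$, and put $v=(\theta\tp_0')^a$. By \eqref{a}, $J=B(v,y)$ is a nonzero section on $S'$. Its height is at most $a\delta+2h\sim a\delta$.

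\emph{Case A: $J(\phi)=0$.} Then $J$ vanishes on the curve $\phi(X)$, which meets $X'$ in all points $P^q$ with $P$ good. By \eqref{many} and \eqref{nu},
\begin{equation}\label{A}
a^2\nu\ge(1-a/\lambda-o(1))\,q .
\end{equation}

\emph{Case B: $J(\phi)\ne0$.} Take local coordinates $u_1,u_2$ on $S'$ centred at $\phi$, where $u_1$ is $t_1'$ minus its value. Up to a scalar multiple of $v$,
\begin{equation}\label{expand}
\tp'(y)=\psi(\xi)+v\,u_1^a+O(u_1^{2a},u_2^b).
\end{equation}
Since $B(\tp'(y),y)=0$, we get $B(\psi(\xi),y)=(\text{unit})\,u_1^a+O(u_2^b)$. By \eqref{ordpsi}, the order of $u_1$ on $C$ is at least $(1-o(1))\nu/a$. The same holds on $\Gamma$, which has contact $n/a$ with $C$. Substituting $\Gamma$ into \eqref{expand} gives
\begin{equation}\label{B1}
N\ge(1-o(1))\,a\nu .
\end{equation}
In both cases $N\gtrsim m$.

Now write $\psi=\psi_0^{N_0}$ on $S$, with $N_0$ maximal; clearly $N_0\le N$. Suppose $N_0<\min(N,ab)$. Then the coordinates of $\psi_0$ lie in $\cK_{ab/N_0}$. Their derivatives with respect to $t_1$ are not all zero, vanish on $X$, and have height $\lesssim\lambda^2q/N_0+\delta$. This contradicts \eqref{gen2}. So $N_0\ge\min(N,ab)\gtrsim m$. Thus $\psi_0$ has height $o(g)$, and so $X$ remains nef when its base points are resolved. Hence the curve $\psi(X)$ is nef.

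Suppose that we are in Case B and that $N<ab$, so that $N_0=N$. The expansion \eqref{expand}, at a general point, shows that the line spanned by $\psi$ and $v\circ\tp$ is the $N$-th power of the image of $d\psi_0$. So at $\xi$ this line has height at most $N\delta+o(c)$. Differentiating \eqref{ident} shows that it is orthogonal to $\xi^q$. It is not orthogonal to $\phi$, although its point $\psi(\xi)$ is. Pairing it with $\phi$ therefore gives a nonzero section which vanishes on the coincidence divisor of $\phi$ and $\xi^q$. So $c\le N\delta+o(c)$. Since $\nu c\sim q\delta$, we conclude that
\begin{equation}\label{B2}
N\ge(1-o(1))\,q/\nu\qquad\text{in Case B with }N<ab .
\end{equation}

\subsection*{Step 9. Conclusion}
The point $\chi=\tp(\psi(\xi))$ is an $aN$-th power. By \eqref{hodge} its height is $\lesssim\lambda^3q$. At every good $P$ it specializes to $P^q$. If $\chi\ne\xi^q$, then
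$$\min(q,aN)\,g\lambda/a\lesssim\co(\chi,\xi^q)\lesssim q^2+\lambda^3q ,$$
which is false because $N\gtrsim m$. So $\chi=\xi^q$. Thus $\psi(\xi)$ is one of the points $z$ of Step 6, and $h(\psi(\xi))\lesssim q^2/a$ by \eqref{z}.

We claim that
\begin{equation}\label{Nb}
N\le q/b .
\end{equation}
The section $\tp_0\wedge\theta_i\tp_0$ has height $O(\delta)$, while $\psi(X)\cdot X\gtrsim g$. So $d\tp_0\ne0$ at $\psi(\xi)$, and $\tp$ has there an expansion like \eqref{expand}. If $q/N<b$, the leading term of this expansion along $\psi(X)$ is the linear one. So the tangent line of $X'$ at $\xi^q$ is spanned by the values of $\tp$ and $(\theta_i\tp_0)^a$ at $\psi(\xi)$. By \eqref{hodge}, this line has height
$$\lesssim(a\pi/s+\lambda)\,h(\psi(\xi))\lesssim sq^2\ll qg .$$
But the tangent line of $X'$ at $\xi^q$ has height $q(2g-2+2Q)$. This proves \eqref{Nb}.

We deduce that $b^2\lesssim\pi$. In Case A, \eqref{A} and $a^2\le N\le q/b$ give $b\lesssim\nu$. In Case B with $N<ab$, \eqref{B2} gives $b\le(1+o(1))\nu$. In these two cases $b^2\lesssim\nu\lambda\sim\pi$. If $N\ge ab$, then $b^2\le q/a\lesssim\pi$.

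So the multiplicity in \eqref{multpsi} exceeds $\tau$. By uniqueness, $\tp(\psi(x))=x^q$ on all of $S$. Hence $\tp$ is purely inseparable, $\beta=ab$ and $(ab)^3=q^2$. Put $\rho=\sqrt{ab}=q^{1/3}$. This is a power of $p$, and $\ell>1$, so $2a\le\rho\le b/2$. By \eqref{Nb}, $N\le a\rho\le ab/2$.

In Case B, \eqref{B2} and \eqref{Nb} give $\nu\ge(1-o(1))b$. Then \eqref{B1} gives $N\ge(1-o(1))ab$, a contradiction.

In Case A, we have $\lambda^2\ge(1-o(1))\pi\ge(2-o(1))\rho^2$, so $a/\lambda\le0.36$. Since $q=ab\rho\ge2a^2b$, \eqref{A} gives $\nu\ge1.2\,b$. This contradicts \eqref{ab}. Proposition \ref{exotic} is proved. \qed

\section{One-dimensional families}\label{s7}

Every large point now satisfies (ii) of Proposition \ref{dich}. By \eqref{Xi}, the points with $c<\frac34mh$ contribute at most $\frac34Q\delta$ to $\Omega\cdot X_1$. So we may choose a large $\phi$ with $c\ge\frac34mh$. Put $\Delta_0=\tp(G)\subset S_0'$. We enlarge $\Sigma$ to the set of all $P\in X$ with $P^q\in\Delta_0$.

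\subsection*{The fibration}
Let $E$ be the image in $S$ of a component of a general fibre of $\tp$, and put $\omega=L\cdot E$. The corresponding hyperplane section contains $aE$, and $a\ge\lambda/3$. So $\omega\le s/a$, and by \eqref{sizes} we have $\omega^2\ll s$ and $\omega\ll\lambda$.

The curve $E$ moves and $E^2\le\omega^2/s<1$. So $E$ is the general fibre of a morphism $f_0:S\to Y_0$ onto a curve. By \eqref{hodge} the conjugate of $E$ under $\Phi$ is disjoint from $E$, so $\Phi$ permutes the fibres.

The restriction of $f_0$ to $X$ has degree $M_0\sim m\omega$. It is separable, for otherwise $f_0^*\Omega^1_{Y_0}$ would map nontrivially to the conormal bundle of $X$, giving $X^2\le2M_0$. Pulling back a hyperplane by $\tp$ gives $(1+o(1))jh\ge aM_0\deg\Delta_0$. So by \eqref{j},
\begin{equation}\label{degD}
\deg\Delta_0\lesssim s^2/\lambda .
\end{equation}

For every $y\in\Delta_0$, the section $S_y$ contains $a$ times a fibre. Taking $y=P^q$ and using \eqref{fund}, we see that $f_0|_X$ is totally ramified at every $P\in\Sigma$. The same then holds at $\Phi(P)$.

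For $P,P_1\in\Sigma$, let $u$ be the quotient of the linear forms $P^q$ and $P_1^q$. Its divisor on $X$ is
\begin{equation}\label{divu}
q(P-P_1)+\Phi(P)-\Phi(P_1).
\end{equation}
This is supported at totally ramified points. So $u^{M_0}$ is a constant times the norm of $u$, and
\begin{equation}\label{norm}
u^{M_0}\in k(Y_0).
\end{equation}

\begin{lemma}
The degree $M_0$ is not a power of $p$.
\end{lemma}

\begin{proof}
Suppose it is. By \eqref{norm} and separability, $u\in k(Y_0)$. So $M_0$ divides the divisor \eqref{divu}, which forces $P=P_1$. Thus $\Sigma=\{P\}$.

Let $\Delta\subset\bar S'$ be the curve traced by $\phi$, and put $e=L'\cdot\Delta$. Then $e\le s^2$, either by \eqref{degD} or because $\Delta$ lies over the singular locus. By the projection formula,
$$c\le(h/e)\,\Delta\cdot X',\qquad h/e\le Q .$$
So $\Delta\cdot X'\ge\frac34me$, and this intersection is concentrated at $P^q$. The hyperplane $\Phi(P)$ has contact at least $q>e$ with $X'$ at $P^q$. Hence it contains $\Delta$. Therefore $\Delta\cdot E'\le\omega$ on $S'$.

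Let $\hat S\to\bar S'$ be the normalized graph of $f_0'$. Its exceptional curves $E_i$ dominate $Y_0'$. Write the pull-back of $X'$ as $X'+\sum a_iE_i$. Then $\sum a_i$ is at most the length of the subscheme of $X'$ common to all general fibres in $\bar S'$. Two distinct curves of degree $\omega$ meet in length at most $\omega^2$, so $\sum a_i\le\omega^2$. Also $\Delta\cdot E_i\le e$. Hence passing to $\hat S$ lowers $\Delta\cdot X'$ by at most $\omega^2e\ll me$.

On $\hat S$, a local parameter of $Y_0'$ has order $M_0>\omega$ on $X'$ at $P^q$. If $\Delta$ were not in a fibre, that parameter would have order at most $\omega$ on $\Delta$. We would get $\Delta\cdot X'\le\omega$ on $\hat S$, which is false. So $\Delta$ lies in a fibre. Then $e\le\omega$ and $c\le Q(M_0+\omega^3)$. This gives $\lambda\le2\omega$, a contradiction.
\end{proof}

\begin{lemma}\label{tame}
At every place, the order of coincidence of $\phi$ and $\xi^q$ is at most $q$. All points of $\Sigma$ are rational, and the quotients $u$ lie in $k(Y_0)$.
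\end{lemma}

\begin{proof}
Let $P\in\Sigma$, with local parameter $t$, and normalize orders by $t$. Since $M_0$ is not a power of $p$, the point $\xi$ has a conjugate $\xi_1$ over $Y_0$ with $t(\xi_1)-t(\xi)$ of order one. The form $\phi$ vanishes doubly on $X$ at $\xi_1$. By \eqref{fund}, either the form $\xi^q$ or its derivative along $X$ has order exactly $q$ at $\xi_1$. This proves the first assertion. It follows that
\begin{equation}\label{Sigma}
|\Sigma|\ge c/q\ge\lambda m .
\end{equation}

By \eqref{norm}, $k(Y_0)(u)$ is a tame Kummer extension of $k(Y_0)$, unramified away from the support of \eqref{divu}. It is totally ramified at every point of $\Sigma$. So it is trivial, and $M_0$ divides \eqref{divu}. Choosing $P_1$ with $\{P,\Phi(P)\}$ and $\{P_1,\Phi(P_1)\}$ disjoint, we get $\Phi(P)=P$.
\end{proof}

\subsection*{A self-dual curve}
Let $U\subset k^{r+1}$ be the span of $\Sigma$. It is defined over $\F_{q^2}$, and $U'$ is the span of the $P^q$. By \eqref{degD} and \eqref{Sigma}, $|\Sigma|>\deg\Delta_0$. So $\Delta_0\subset\P(U')$.

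On $X$, the linear forms in $U'$ have no common zero. By Lemma \ref{tame} they come from a line bundle on $Y_0$ of degree $Q/M_0\le2s<|\Sigma|$. So no nonzero form in $U'$ vanishes on $\Sigma$, and $B$ is a perfect pairing of $U$ with $U'$.

Project onto $\P(U)$ from $\P(U'^\perp)$. The image of $X$ is a curve $\bar Y$ of degree $\mu\le2s$. Let $Y$ be its normalization. The map $f:X\to Y$ has degree $M=Q/\mu$, so it is separable. The hyperplane $P^q$ cuts $\mu f(P)$ on $Y$, so $f$ is totally ramified at each $P\in\Sigma$.

By \eqref{gen}, the cone over $\bar Y$ contains $S_0$. The projection is the identity on $\P(U)$, so $\Delta_0=\bar Y'$.

By Lemma \ref{tame}, the order of coincidence of $\phi$ and $\xi^q$ over $P$ is at most that of $\phi$ and $P^q$. The multiplicities of $\Delta_0$ exceed $1$ by at most $\mu^2$ in total. Hence $c\le(h/\mu)(|\Sigma|+\mu^2)$, and so
\begin{equation}\label{Sigma2}
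|\Sigma|\ge(\tfrac34-o(1))\,m\mu\gg\mu^2 .
\end{equation}
In particular $M|\Sigma|\ge g$.

\begin{lemma}\label{corr}
There are a purely inseparable map $\alpha:Y\to Y'$ of degree $a$ and an integer $e\ge1$ such that
$$\dv B|_{Y\times Y'}=e\,\{y=\alpha(x)\}+e\,\{x=\alpha'(y)\}.$$
\end{lemma}

\begin{proof}
The divisor has bidegree $(\mu,\mu)$ and contains no fibre. For $z\in f(\Sigma)$, it meets each of $Y\times\{z^q\}$ and $\{z\}\times Y'$ only at $(z,z^q)$.

Take a component. After replacing one factor by a Frobenius twist, both of its projections are separable, of degrees $d_1\ge d_2$ say. By the Hodge index theorem and adjunction, the discriminant of the projection of degree $d_1$ has degree at most $2d_1d_2+d_2(2g(Y)-2)$. This is at most $d_1(2\mu+\mu^2)$. Each point of $f(\Sigma)$ contributes at least $d_1-1$. By \eqref{Sigma2}, $d_1=1$. So every component is the graph of a purely inseparable map in one direction or the other. We assign to it its degree or the inverse of its degree, a number in $[1/\mu,\mu]$.

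Two distinct components, whose numbers have ratio $R\ge1$, give a purely inseparable self-map $\sigma\ne1$ of $Y$ of degree $R$ fixing $f(\Sigma)$. A quotient $u$ as above has divisor $\mu(z-z_1)$ on $Y$. Scale it to take the value $1$ at a third point of $f(\Sigma)$. Then $u\circ\sigma=u^R$. These functions generate $k(Y)$, so $R>1$. Moreover $u$ takes at most $R+1$ values on $f(\Sigma)$, so $|\Sigma|\le\mu(R+1)$. By \eqref{Sigma2}, $R>\mu$. Hence there are at most two components.

The component through $(f(\xi),\phi)$ is the graph of a map $\alpha$ of degree $a>1$. Symmetry gives the other one, with the same multiplicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{kappa1} we may assume $\kappa\ge2$, so Lemma \ref{corr} applies. The map $\sigma=\alpha'\alpha$ is purely inseparable of degree $a^2$. So it is the Frobenius map of an $\F_{a^2}$-structure on $Y$, and it fixes $f(\Sigma)$. The hyperplane $\alpha(z)$ cuts $e(az+\sigma(z))$ on $Y$. Hence $\mu=e(a+1)$, and $\sigma=-a$ on the Jacobian of $Y$. Thus $Y$ is maximal over $\F_{a^2}$.

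Put $z=f(\xi)$, so that $\phi=\alpha(z)$. The point $\sigma(z)\in\P(U)$ is a linear form of height $a^2Q\ll q^2$. On $S'$ it factors through the projection to $Y'$, on which it cuts $e(a\,\alpha(z)+\alpha\sigma(z))$. So its order on $C$ at $\phi$ is at least $a$. Since $ac\gtrsim\lambda^2mq\gg q^2$, Lemma \ref{liou} shows that it vanishes at $\xi^q$.

Therefore $z^q$ equals $\alpha(z)$ or $\alpha\sigma(z)$, and $q$ equals $a$ or $a^3$. As $a\le s$, we have $q=a^3$, and $\sigma^3=\Phi$. Finally $M=Q/\mu=(a^2-a+1)/e$. So $X$ is of type (II). This contradicts the choice of our sequence.
\end{proof}

\section{On the spectrum of genera}\label{s8}

\begin{corollary}
Let $q$ be a prime power which is not a cube. All implied constants below are absolute.
\begin{enumerate}
\item The genus of every $\F_{q^2}$-maximal curve is $q^2/2d+O(q)$ for some positive integer $d$.
\item If $1\le d\le\sqrt q/(2A_0)-1$, there is no $\F_{q^2}$-maximal curve of genus $g$ with
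$$\frac{q^2}{2(d+1)}+\frac{3q}2<g<\frac{q^2}{2d}-q .$$
\item The spectrum has $O(q^{3/2})$ elements, and $O(q^3/g_0)$ of them exceed a given $g_0>0$.
\item An $\F_{q^2}$-maximal curve of genus $g\ge A_0q^{3/2}$ has Frobenius dimension greater than $q^2/4g$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume $A_0\ge3$. Type (II) does not occur, so every curve with $g\ge A_0q^{3/2}$ is of type (I). This gives (2). It also gives (1) for these curves, and for $0<g<A_0q^{3/2}$ we take $d=\lceil q^2/2g\rceil$. The case $g=0$ is trivial. Each $d$ accounts for $O(q)$ genera, and $d\le q^2/g$; this gives (3). Finally $d\ge q^2/(2g+2q)\ge q^2/2g-1$, which gives (4).
\end{proof}

\begin{remark}
The same statements hold for every $q$ if the curves of type (II) are left out. Part (2) exhibits of the order of $\sqrt q$ gaps, while \cite{mw} gives of the order of $q^{1/3}$. The final remark of \cite{ckt} asks for the maximal curves of Frobenius dimension $3$. Part (4) shows that, when $q$ is not a cube, a curve of any Frobenius dimension $r$ has either $g>q^2/4r$ or $g<A_0q^{3/2}$.
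\end{remark}

\begin{remark}\label{open}
We expect that, for $A_0$ large, every curve of type (I) is a quotient of the Hermitian curve by a group of order $d$, and every curve of type (II) is a quotient of the Giulietti--Korchm\'aros curve. Ma and Wang \cite{mw} identify all maximal curves of genus at least $g_*$ when $q\ge125$. We have not proved these identifications in the larger range of Theorem \ref{main}, and we have not computed $A_0$.
\end{remark}

\end{document}
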